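\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Crit}{\operatorname{Crit}}
\renewcommand{\d}{\,\mathrm{d}}

\title[Semiconcavity of nonlocal free boundaries]{Semiconcavity of the free boundary in nonlocal obstacle problems and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the singular set in obstacle problems for stable operators of any order $2s\in(0,2)$. First, for the parabolic problem in $\R^n$, we prove that at almost every time the singular set has zero $(n-2)$-dimensional measure; in the plane, it is empty. Then, we prove the same for almost every solution of the elliptic problem. Both results rest on the semiconcavity of the time at which a point leaves the contact set.
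\end{abstract}

\maketitle

\section{Introduction}
The question behind this work is how much of the free boundary in a nonlocal obstacle problem can be singular. Let $n\geq 2$, $0<s<1$, and
\begin{equation}\label{eq:L}
Lf(x):=\int_{\R^n}\Bigl(f(x)-\frac{f(x+y)+f(x-y)}{2}\Bigr)K(y)\d y,
\end{equation}
where $K$ is even, measurable, and $\lambda|y|^{-n-2s}\leq K(y)\leq\Lambda|y|^{-n-2s}$ for constants $0<\lambda\leq\Lambda$. We call $L$ \emph{stable} if, in addition, $K$ is homogeneous of degree $-n-2s$. The model case is $(-\Delta)^s$. For $\varphi\in C_0^\infty(\R^n)$, we consider the bounded solution of
\begin{equation}\label{eq:par}
\begin{aligned}
\min\{\partial_tu+Lu,\,u-\varphi\}&=0,&&\text{in }\R^n\times(0,\infty),\\
u(\cdot,0)&=\varphi,&&\text{in }\R^n,
\end{aligned}
\end{equation}
and its free boundary at time $t$, namely $\Gamma_t:=\partial\{u(\cdot,t)>\varphi\}$. For stable operators, the free boundary splits into regular points, near which it is of class $C^{1,\gamma}$, and singular points, see Definition \ref{def:regular}.

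Our first result is that singular points are rare at almost every time.

\begin{thm}\label{thm:par}
Let $L$ be stable and $u$ solve \eqref{eq:par}. Then, for almost every $t>0$, the set $\Gamma_t$ has locally finite $\cH^{n-1}$-measure, and there is a closed set $\Sigma_t\subset\Gamma_t$ with
\[
\cH^{n-2}(\Sigma_t)=0
\]
such that all points of $\Gamma_t\setminus\Sigma_t$ are regular and $\Gamma_t\setminus \Sigma_t$ is locally a $C^{1,\gamma}$ hypersurface. In particular, if $n=2$, there are no singular points at almost every time.
\end{thm}

The regularity of solutions of \eqref{eq:par} was studied by Caffarelli and Figalli \cite{CF}. Regular points were analyzed by Barrios, Figalli, and Ros-Oton \cite{BFR} for $(-\Delta)^s$ with $s>1/2$, and by Figalli, Ros-Oton, and Serra \cite{FRS3} for stable operators with $s\geq1/2$. In the range $s\geq 1/2$, we know of no earlier bound on the size of the singular set, even for the fractional Laplacian. For $s<1/2$, Ros-Oton and Torres-Latorre \cite{RT} proved that the singular set has zero $\cH^{n-1}$-measure at almost every time. Theorem \ref{thm:par} gains one dimension over this result and holds for all $s$. It is a nonlocal counterpart of the regularity at almost every time in the Stefan problem, which is known up to dimension three by \cite{FRS2}.

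In applications, $u$ is the value of an optimal stopping problem for a jump process, such as the price of an American option, and $\Gamma_t$ is the exercise boundary.

The second result concerns the elliptic problem. Here, $t>0$ is a parameter which lowers the obstacle, and $u(\cdot,t)$ solves
\begin{equation}\label{eq:ell}
\min\{Lu,\,u-\varphi+t\}=0\quad\text{in }\R^n,\qquad \lim_{|x|\to\infty}u(x,t)=0.
\end{equation}
We now write $\Gamma_t:=\partial\{u(\cdot,t)>\varphi-t\}$.

\begin{thm}\label{thm:ell}
Let $L$ be stable and $u$ solve \eqref{eq:ell}. Then, the conclusions of Theorem \ref{thm:par} hold for almost every $t>0$. In particular, in the plane, the free boundary is generically regular for every stable operator.
\end{thm}

Regular points of \eqref{eq:ell} are understood by the works of Caffarelli, Salsa, and Silvestre \cite{CSS} and Caffarelli, Ros-Oton, and Serra \cite{CRS}; see also \cite[Ch. 4]{FR2}. For the fractional Laplacian, Fern\'andez-Real and Ros-Oton \cite{FR1} showed that the set of non-regular points can be very large for a particular smooth obstacle, but generically has dimension at most $n-2$. It is generically empty for $n\leq3$, by \cite{FT} for $s=1/2$ and by \cite{CC} for all $s$. These proofs use the extension problem and Almgren's frequency formula, which are not available for other kernels. Theorem \ref{thm:ell} adds nothing for $(-\Delta)^s$. For general stable operators it is, to our knowledge, the first generic regularity result, and it needs no smoothness of $K$. See \cite{DFV} for a recent generic regularity theorem for nonlocal minimal surfaces.

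Both theorems come from one structural fact. Set $v:=u-\varphi$ for \eqref{eq:par} and $v:=u-\varphi+t$ for \eqref{eq:ell}. In both cases, $v$ is non-negative and non-decreasing in $t$. Define the \emph{detachment time}
\[
\tau(x):=\sup\{t>0:\ v(x,t)=0\}\in[0,\infty],\qquad \sup\emptyset:=0,
\]
so that $\{v>0\}=\{t>\tau(x)\}$, and let $U:=\{0<\tau<\infty\}$. We denote the superdifferential of $\tau$ by $\partial^+\tau$. The following result does not require homogeneity of the kernel.

\begin{thm}\label{thm:structure}
Let $L$ be as in \eqref{eq:L} and $u$ solve \eqref{eq:par} or \eqref{eq:ell}.
\begin{enumerate}
\item[(i)] The function $\tau:\R^n\to[0,\infty]$ is continuous, and it is locally semiconcave in $U$.
\item[(ii)] For every $t>0$, the set $\Sigma_t:=\{x\in\Gamma_t:\ 0\in\partial^+\tau(x)\}$ is closed, and $\Gamma_t$ is a Lipschitz graph near each point of $\Gamma_t\setminus\Sigma_t$.
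\item[(iii)] For almost every $t>0$, $\cH^{n-2}(\Sigma_t)=0$ and $\Gamma_t$ has locally finite $\cH^{n-1}$-measure.
\end{enumerate}
\end{thm}

The idea is as follows. The average of two opposite translates of $v$ by $\pm h$ is a supersolution and lies above $v$, both up to errors of order $|h|^2$. We compare it with $v$ delayed by $M|h|^2$. The delay lowers $v$ by a multiple of $M|h|^2$ on a fixed ball. At a maximum point of the difference, the nonlocal operator feels this ball, whatever the shape of the contact set. For large $M$, this contribution exceeds the errors, so they can be removed altogether. The resulting inequality, see Proposition \ref{prop:main}, restricts to the semiconcavity of $\tau$ on the contact set. The size of the singular set then becomes a question of Sard type.

Section \ref{sec:prelim} contains the definitions and the results that we quote. Section \ref{sec:basic} collects estimates for $v$. In Section \ref{sec:semi}, we prove the comparison lemma and the semiconcavity of $\tau$. In Section \ref{sec:sing}, we estimate the critical set of $\tau$ and show that it contains all the singular points.

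\section{Acknowledgement}
The maximum point argument comes from the paper of Ataei and Tavakoli \cite[Lem. 6.1]{AT}, who use it to prove Hopf's lemma and the isolation of a first eigenvalue in rough domains. They trace it back to Greco and Servadei \cite{GS}. Our Lemma \ref{lem:key} is a local and quantitative form of it. Related lemmas have been applied to first derivatives of solutions of obstacle problems, see \cite{CSS,CRS}. The Lipschitz continuity of $\tau$ was proved in \cite{RT} for \eqref{eq:par} with $s<1/2$, and it goes back to Caffarelli \cite{C} in the Stefan problem. Deducing generic regularity from the flatness of a time function at singular points is the strategy of \cite{M,FRS1,FR1}. The new step here is to apply the comparison to second differences in $(x,t)$.

\section{Preliminaries}\label{sec:prelim}
We treat the two problems together. Let $g:=L\varphi$, which is smooth and bounded together with all its derivatives, and let $g_-:=\max\{-g,0\}$. Define
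\[
P:=\omega\,\partial_t+L,\qquad \omega:=1\ \text{ for \eqref{eq:par}},\qquad\omega:=0\ \text{ for \eqref{eq:ell}}.
\]

\subsection{Notions of solutions}
Differential inequalities are understood in the sense of distributions, for bounded continuous functions. Since $P$ is linear and translation invariant, this is equivalent to the viscosity sense. Both problems have a unique solution, which is bounded and continuous; see \cite{CF,RT} and \cite[Ch. 3--4]{FR2} for these standard facts. In terms of $v$, the equations read
\begin{equation}\label{eq:v}
v\geq0,\qquad Pv+g\geq0\ \text{ in }\R^n\times(0,\infty),\qquad Pv+g=0\ \text{ in }\{v>0\}.
\end{equation}
For \eqref{eq:ell}, the joint continuity of $v$ in $(x,t)$ is part of the proof of Lemma \ref{lem:basic}.

\begin{lem}\label{lem:maxpoint}
Let $I$ be an open interval and $Z$ be bounded and continuous in $\R^n\times I$. Assume that $Z$ attains its supremum at $X_0=(x_0,t_0)$ and that $PZ\leq f$ near $X_0$, where $f$ is continuous. Then,
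\[
0\leq\int_{\R^n}\bigl(Z(X_0)-Z(y,t_0)\bigr)K(y-x_0)\d y\leq f(X_0).
\]
\end{lem}

\begin{proof}
Let $Z_j,f_j$ be mollifications of $Z,f$ in $(x,t)$, so that $PZ_j\leq f_j$ pointwise near $X_0$. Let $\chi(X):=|X-X_0|^2/(1+|X-X_0|^2)$ and $\epsilon>0$, and let $J\subset I$ be a compact interval with $t_0$ in its interior. We have $Z_j\leq Z(X_0)$ and $Z_j(X_0)\to Z(X_0)$. Hence, for large $j$, $Y_j:=Z_j-\epsilon\chi$ attains its maximum over $\R^n\times J$ at points $(x_j,t_j)\to X_0$. There, $\partial_tY_j=0$ and
\[
\int_{\R^n}\bigl(Y_j(x_j,t_j)-Y_j(x_j+y,t_j)\bigr)K(y)\d y\leq f_j(x_j,t_j)+\epsilon\|P\chi\|_\infty.
\]
The integrand is non-negative. We apply Fatou's lemma and let $\epsilon\to0$.
\end{proof}

\begin{lem}\label{lem:weakmp}
Let $Z$ be bounded and continuous. Then, $Z\leq 0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $Z$ is defined on $\R^n$, $\limsup_{|x|\to\infty}Z\leq0$, and $LZ\leq0$ in $\{Z>0\}$;
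\item[(b)] $Z$ is defined on $\R^n\times[0,T]$, $Z(\cdot,0)\leq0$, and $\partial_tZ+LZ\leq0$ in $\{Z>0\}\cap\{0<t<T\}$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), a positive supremum would be attained, and Lemma \ref{lem:maxpoint} would force $Z$ to be a positive constant. In case (b), suppose that $Z(x_1,t_1)>0$ with $t_1<T$, and let $A:=\sup Z$. Take a smooth $\theta\geq0$ on $[0,T]$ with $\theta'>0$, $\theta(t_1)<Z(x_1,t_1)$, and $\theta(T)\geq A$. Take a smooth $\chi\geq0$ which vanishes in $B(0,1)$ and equals $1$ outside $B(0,2)$. For $R>|x_1|$, the function $Z-\theta(t)-A\chi(x/R)$ has a positive maximum at an interior point. Lemma \ref{lem:maxpoint} gives $0\leq-\min\theta'+CAR^{-2s}$, which is false for large $R$.
\end{proof}

\subsection{Semiconcave functions}
A function $\tau$ is locally semiconcave in an open set $U$ if, near each point, $\tau-C|x|^2$ is concave for some $C$. For continuous $\tau$, this is equivalent to $\tau(x+h)+\tau(x-h)-2\tau(x)\leq C|h|^2$ locally. The superdifferential $\partial^+\tau(x)$ is the set of all $q\in\R^n$ such that
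\begin{equation}\label{eq:super}
\tau(y)\leq\tau(x)+q\cdot(y-x)+C|y-x|^2\quad\text{for $y$ near $x$}.
\end{equation}
The constant $C$ and the size of the neighborhood can be chosen locally uniformly in $x$. The set $\partial^+\tau(x)$ is non-empty, compact, convex, and upper semicontinuous in $x$, and it equals $\{\nabla\tau(x)\}$ at points of differentiability, see \cite[Ch. 3]{CS}. Hence,
\[
\Crit(\tau):=\{x\in U:\ 0\in\partial^+\tau(x)\}
\]
is relatively closed in $U$.

\subsection{Regular free boundary points}
The next theorem gathers the known results that we use. It enters only in the proofs of Theorems \ref{thm:par} and \ref{thm:ell}.

\begin{thm}\label{thm:known}
Let $L$ be stable, $t_0>0$, $x_0\in\Gamma_{t_0}$, and $m(r):=\sup_{B(x_0,r)}v(\cdot,t_0)$. Below, $\gamma$ is some positive exponent.
\begin{enumerate}
\item[(a)] \textup{(\cite[Thm. 1.1]{CRS})} Let $u$ solve \eqref{eq:ell}, and let $\{v(\cdot,t_0)=0\}$ have positive lower density at $x_0$. Then, either $m(r)\asymp r^{1+s}$ as $r\to0$ and $\Gamma_{t_0}$ is a $C^{1,\gamma}$ hypersurface near $x_0$, or $m(r)=O(r^{1+s+\alpha})$ for some $\alpha>0$.
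\item[(b)] \textup{(\cite{FRS3}; \cite{BFR} for $(-\Delta)^s$, $s>1/2$)} Let $u$ solve \eqref{eq:par} and $s\geq1/2$. Call $x_0$ degenerate if $m(r)=O(r^{1+s+\alpha})$ for some $\alpha>0$ when $s>1/2$, and if $m(r)=O(r^{2-\epsilon})$ for all $\epsilon>0$ when $s=1/2$. If $x_0$ is not degenerate, then $\partial\{v>0\}$ is a $C^{1,\gamma}$ hypersurface of $\R^{n+1}$ near $(x_0,t_0)$.
\item[(c)] \textup{(\cite{RT})} Let $u$ solve \eqref{eq:par} and $s<1/2$. Then, $\tau$ is of class $C^{1,\gamma}$ near $x_0$.
\end{enumerate}
\end{thm}

The obstacle in \cite{CRS} tends to zero at infinity. This causes no loss. Indeed, $u\geq0$ in \eqref{eq:ell} by Lemma \ref{lem:weakmp}(a). Hence, $u(\cdot,t)$ is also the solution for the obstacle $\varphi-t\xi$, where $\xi\in C_0^\infty(\R^n)$, $0\leq\xi\leq1$, and $\xi=1$ on $\supp\varphi$. The two obstacles agree near $\Gamma_t\subset\{\varphi\geq t\}$.

\begin{defn}\label{def:regular}
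A point $x_0\in\Gamma_{t_0}$ is \emph{regular} if the first alternative holds in case (a), if it is not degenerate in case (b), and if $\nabla\tau(x_0)\neq0$ in case (c). Otherwise, it is \emph{singular}.
\end{defn}

\section{Monotonicity and semiconvexity of solutions}\label{sec:basic}
If $u$ solves \eqref{eq:par} and $g\geq0$ everywhere, then $v\equiv0$ and there is nothing to prove. We exclude this case from now on. For $\eta>0$, let
\[
D_\eta(x,t):=v(x,t+\eta)-v(x,t).
\]
Estimates of the following type are known, see \cite{BFR,CRS,RT}. We include a proof.

\begin{lem}\label{lem:basic}
There is a ball $B^*$ such that, for every $T>0$, there are $c,C>0$ with
\begin{align}
D_\eta\geq0\ \text{ everywhere},\qquad D_\eta(x,t)&\geq c\eta\ \text{ for }x\in B^*,\label{eq:mono}\\
|v(x+h,t)-v(x,t)|&\leq C|h|,\label{eq:lip}\\
v(x+h,t+k)+v(x-h,t-k)-2v(x,t)&\geq-C(|h|^2+k^2),\label{eq:semiconvex}
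\end{align}
whenever all the times involved lie in $(0,T]$.
\end{lem}

\begin{proof}[Proof for \eqref{eq:ell}]
By Lemma \ref{lem:weakmp}(a), $u(\cdot,t)$ lies below every bounded continuous $w\geq0$ with $Lw\geq0$ and $w\geq\varphi-t$. The choices
\[
w=u(\cdot+h,t)+C|h|,\qquad w=\tfrac12u(\cdot+h,t+k)+\tfrac12u(\cdot-h,t-k)+C|h|^2
\]
give \eqref{eq:lip} and \eqref{eq:semiconvex}. In the same way, $u(\cdot,t+\eta)\leq u(\cdot,t)\leq u(\cdot,t+\eta)+\eta$, that is, $0\leq D_\eta\leq\eta$. Finally, let $u_*$ be the solution, vanishing at infinity, for the obstacle $\xi$ defined above. Then, $w=u(\cdot,t+\eta)+\eta u_*$ is admissible, so $D_\eta\geq\eta(1-u_*)$. We take for $B^*$ a ball on which $u_*\leq1/2$.
\end{proof}

\begin{proof}[Proof for \eqref{eq:par}]
Lemma \ref{lem:weakmp}(b) and \eqref{eq:v} give the following rule, for continuous $W$ bounded on bounded time intervals and $t_1\geq0$:
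\begin{equation}\label{eq:rule}
W\geq0,\quad PW+g\geq0,\quad W(\cdot,0)\geq v(\cdot,t_1)\quad\Longrightarrow\quad W(x,t)\geq v(x,t_1+t).
\end{equation}
With $t_1=0$, the choices $W=v(x,t+\eta)$ and $W=v(x+h,t)+\|\nabla g\|_\infty|h|t$ yield $D_\eta\geq0$ and
\begin{equation}\label{eq:lipt}
|v(x+h,t)-v(x,t)|\leq\|\nabla g\|_\infty\,t|h|,
\end{equation}
which is \eqref{eq:lip}.

\emph{Step 1: short times.} Let $C_0:=\|Lg\|_\infty$. The function $w:=-tg-C_0t^2/2$ satisfies $Pw+g\leq0$, so $w\leq v$ by Lemma \ref{lem:weakmp}(b). Next, given $\epsilon>0$, choose a smooth $G$ with bounded derivatives and $g_-\leq G\leq g_-+\epsilon$. Apply \eqref{eq:rule} to $W=tG+\|LG\|_\infty t^2/2$. Since $\epsilon$ is arbitrary, we obtain
\begin{equation}\label{eq:short}
\eta g_--C_0\eta^2/2\leq v(\cdot,\eta)\leq\eta g_-+\eta\,\epsilon(\eta),\qquad \lim_{\eta\to0}\epsilon(\eta)=0.
\end{equation}
By monotonicity, $v>0$ in $\{g<0\}\times(0,\infty)$. Hence, $PD_\eta=0$ in this set.

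\emph{Step 2: lower bounds for $D_\eta$.} Take a nonzero $\zeta\in C_0^\infty(\{g<0\})$ with $\zeta\geq0$. The function $L\zeta$ is continuous, and it is negative where $\zeta=0$. Thus, $L\zeta\leq A\zeta$ on $\supp\zeta$ for some $A>0$. By \eqref{eq:short}, $v(\cdot,\eta)\geq c_1\eta\zeta$ for some $c_1>0$ and all small $\eta$. Lemma \ref{lem:weakmp}(b) gives $D_\eta\geq c_1\eta e^{-At}\zeta$ for these $\eta$. Adding small increments, we get \eqref{eq:mono} for any ball $B^*$ with closure in $\{\zeta>0\}$.

The same lemma applies to $-\eta(g+C_0(t+\eta))-D_\eta$, which can be positive only where $g<0$. Therefore,
\begin{equation}\label{eq:Dlower}
D_\eta(x,t)\geq\eta g_-(x)-C_0\eta(t+\eta).
\end{equation}

\emph{Step 3: semiconvexity.} For $0<\eta\leq k$, let
\[
S(x,t):=D_\eta(x,t+k)-D_\eta(x,t).
\]
Where $S<0$, we have $D_\eta(x,t)>0$, so $v(x,t+k)\geq v(x,t+\eta)>0$. Hence, the two translates of $v$ that enter $S$ with a minus sign solve the equation there, and $PS\geq0$ in $\{S<0\}$. By \eqref{eq:short} and \eqref{eq:Dlower}, $S\geq-\eta(2C_0k+\epsilon(\eta))$ at $t=0$. By Lemma \ref{lem:weakmp}(b), this holds for all $t\geq0$. We take $\eta=k/N$, sum over $t=0,\eta,\dots,(N-1)\eta$, and let $N\to\infty$ to find
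\[
v(x,2k)\geq2v(x,k)-2C_0k^2.
\]
By this and \eqref{eq:lipt}, the function
\[
W:=\tfrac12v(x+h,t+2k)+\tfrac12v(x-h,t)+C_0k^2+\|\nabla g\|_\infty k|h|+\|D^2g\|_\infty|h|^2t
\]
satisfies the assumptions of \eqref{eq:rule} with $t_1=k$, for every $k\geq0$. This proves \eqref{eq:semiconvex} for $k\geq0$. The case $k<0$ follows by replacing $(h,k)$ with $(-h,-k)$.
\end{proof}

\section{A comparison lemma and semiconcavity of the detachment time}\label{sec:semi}
In this section, we prove Theorem \ref{thm:structure}(i). In the following lemma, nothing is assumed about the set $\{Z>0\}$.

\begin{lem}\label{lem:key}
Let $I$ be an open interval, $O\subset\R^n\times I$ be open, $Q\subset O$ be compact, and $B^*\subset\R^n$ be a ball. There is $N>0$ with the following property. If $\delta>0$ and $Z$ is a bounded continuous function with
\begin{align*}
Z&\leq\delta,&&\text{in }\R^n\times I,\\
PZ&\leq\delta,&&\text{in }O\cap\{Z>0\},\\
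Z&\leq-N\delta,&&\text{in }B^*\times I,
\end{align*}
then $Z\leq0$ in $Q$.
\end{lem}

\begin{proof}
Take a smooth $\psi$ with $0\leq\psi\leq1$, $\psi=0$ on $Q$, and $\psi=1$ outside a compact set $Q'\subset O$. Suppose that $Z>0$ somewhere in $Q$. Since $Z-\delta\psi\leq0$ outside $Q'$, this function attains a positive maximum at a point $(x_0,t_0)\in Q'$, and $Z(x_0,t_0)>0$. We apply Lemma \ref{lem:maxpoint} to $Z-\delta\psi$ and keep only the part of the integral over $B^*$:
\[
N\delta\int_{B^*}K(y-x_0)\d y\leq\delta\,(1+\|P\psi\|_\infty).
\]
The integral is bounded below by a positive constant, since $x_0$ ranges in a bounded set. This is a contradiction if $N$ is large.
\end{proof}

We now trade the errors in \eqref{eq:lip} and \eqref{eq:semiconvex} for a delay in $t$.

\begin{prop}\label{prop:main}
For every $R\geq1$, there are $M,h_0>0$ such that
\begin{align}
v(x+h,t)&\geq v(x,t-M|h|),\label{eq:first}\\
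v(x+h,t+k)+v(x-h,t-k)&\geq2v\bigl(x,t-M(|h|^2+k^2)\bigr),\label{eq:second}
\end{align}
for $|x|\leq R$, $1/R\leq t\leq R$, and $|h|+|k|\leq h_0$.
\end{prop}

\begin{proof}
Let $I:=(1/(2R),2R)$, $O:=\R^n\times I$, and $Q:=\overline{B(0,R)}\times[1/R,R]$. Let $B^*$ and $c$ be given by Lemma \ref{lem:basic} with $T=3R$, and $N$ by Lemma \ref{lem:key}. For \eqref{eq:first}, define
\[
W(x,t):=v(x+h,t),\qquad\sigma:=|h|,
\]
and for \eqref{eq:second}, define
\[
W(x,t):=\tfrac12v(x+h,t+k)+\tfrac12v(x-h,t-k),\qquad\sigma:=|h|^2+k^2.
\]
We may assume that $\sigma>0$ and $|k|\leq1/(4R)$. By \eqref{eq:v}, the smoothness of $g$, and Lemma \ref{lem:basic}, there is $C_1>0$, independent of $h$ and $k$, such that
\[
W\geq0,\qquad W\geq v-C_1\sigma,\qquad PW+g\geq-C_1\sigma,\qquad\text{in }O.
\]
Set $M:=(N+1)C_1/c$, and choose $h_0\leq 1/(4R)$ so small that $M\sigma\leq1/(4R)$. Consider
\[
Z(x,t):=v(x,t-M\sigma)-W(x,t).
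\]
By \eqref{eq:mono}, $Z\leq C_1\sigma$ in $O$, and $Z\leq C_1\sigma-cM\sigma=-NC_1\sigma$ in $B^*\times I$. Where $Z>0$, we have $v(x,t-M\sigma)>0$ because $W\geq0$. Hence, the delayed function solves the equation there, and $PZ\leq C_1\sigma$ in $\{Z>0\}$. Lemma \ref{lem:key} with $\delta=C_1\sigma$ gives $Z\leq0$ in $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(i)]
For $t>0$, we have $v(x,t)=0$ if and only if $t\leq\tau(x)$. Let $\tau_R:=\min\{\max\{\tau,1/R\},R\}$, $|x|\leq R$, and $|h|\leq h_0$. If $t:=\tau_R(x+h)>1/R$, then $v(x+h,t)=0$, and \eqref{eq:first} gives $\tau(x)\geq t-M|h|$. Thus, in all cases,
\[
\tau_R(x)\geq\tau_R(x+h)-M|h|.
\]
Therefore, $\tau_R$ is $M$-Lipschitz in $B(0,R)$. Since $R$ is arbitrary, $\tau$ is continuous with values in $[0,\infty]$, and $U$ is open.

Now, let $x$ range in a compact subset of $U$, let $R$ be large, and let $|h|$ be small. Define $t$ and $k$ by $t\pm k=\tau(x\pm h)$, so that $|k|\leq M|h|$. The left-hand side of \eqref{eq:second} vanishes, and so does the right-hand side. This means that
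\[
\tau(x)\geq\frac{\tau(x+h)+\tau(x-h)}{2}-M(1+M^2)|h|^2. \qedhere
\]
\end{proof}

\section{Size of the singular set}\label{sec:sing}
We first need a Sard-type lemma. For $n=2$, it is a case of the Morse--Sard theorem for differences of convex functions, see \cite{PZ}.

\begin{lem}\label{lem:sard}
Let $\tau$ be locally semiconcave in an open set $U\subset\R^n$, $n\geq2$. Then, $\cH^{n-2}(\Crit(\tau)\cap\{\tau=t\})=0$ for almost every $t\in\R$.
\end{lem}

\begin{proof}
It suffices to treat the compact set $F:=\Crit(\tau)\cap Q_0$, where $Q_0\subset U$ is a small closed cube. Using \eqref{eq:super} with $q=0$ at both points, we have
\begin{equation}\label{eq:flat}
|\tau(x)-\tau(y)|\leq C|x-y|^2,\quad\text{for }x,y\in F.
\end{equation}
Divide $Q_0$ into congruent closed cubes of side $r$, and let $\mathcal{Q}_r$ consist of those which meet $F$. For $Q\in\mathcal{Q}_r$, let $J_Q$ be the smallest interval containing $\tau(F\cap Q)$. By \eqref{eq:flat}, $|J_Q|\leq Cr^2$.

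Fix an integer $N\geq1$, and call $Q$ full if $|Q\setminus F|<N^{-n}|Q|$. If $Q$ is full, each of its $N^n$ subcubes of side $r/N$ meets $F$. Hence, any two points of $F\cap Q$ are joined by a chain in $F$ with at most $nN$ steps of length at most $2\sqrt n\,r/N$. By \eqref{eq:flat}, $|J_Q|\leq Cr^2/N$. The cubes of $\mathcal{Q}_r$ which are not full have total volume at most
\[
N^n\bigl|\{x:\ 0<\dist(x,F)\leq\sqrt n\,r\}\bigr|,
\]
which tends to zero with $r$, since $F$ is compact. Therefore,
\[
\limsup_{r\to0}\int_\R r^{n-2}\sum_{Q\in\mathcal{Q}_r}1_{J_Q}(t)\d t=\limsup_{r\to0}\sum_{Q\in\mathcal{Q}_r}r^{n-2}|J_Q|\leq\frac{C|Q_0|}{N}.
\]
As $N$ is arbitrary, the limit is zero. By Fatou's lemma, $\liminf_{r\to0}r^{n-2}\sum_Q1_{J_Q}(t)=0$ for almost every $t$. The cubes with $t\in J_Q$ cover $F\cap\{\tau=t\}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(ii) and (iii)]
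Since $\tau$ is continuous, $\Gamma_t=\partial\{\tau<t\}\subset\{\tau=t\}$, and $\Sigma_t=\Gamma_t\cap\Crit(\tau)$ is closed. Part (iii) follows from Lemma \ref{lem:sard} and from the coarea formula for the Lipschitz functions $\tau_R$.

Let $x_0\in U\setminus\Crit(\tau)$, let $p\neq0$ be the element of least norm in $\partial^+\tau(x_0)$, and let $e:=-p/|p|$. By convexity, $q\cdot e\leq-|p|$ for all $q\in\partial^+\tau(x_0)$. By upper semicontinuity,
\begin{equation}\label{eq:direction}
\partial_e\tau\leq-|p|/2,\quad\text{a.e. near }x_0.
\end{equation}
Since $\tau$ is Lipschitz near $x_0$, the contact set $\{\tau\geq\tau(x_0)\}$ is locally the subgraph of a Lipschitz function in the direction $e$. This proves (ii).
\end{proof}

It remains to show that the solution cannot be degenerate at a non-critical point. We use Lemma \ref{lem:key} once more, now as a Hopf lemma for $D_\eta$.

\begin{prop}\label{prop:nondeg}
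Let $L$ be stable, $x_0\in U\setminus\Crit(\tau)$, and $t_0:=\tau(x_0)$. If $\omega=0$ or $s>1/2$, let $\beta\in(s,2s)$ be arbitrary. If $\omega=1$ and $s=1/2$, let $\beta<1$ be close enough to $1$, depending on $x_0$. Then, there is $c>0$ such that
\[
\sup_{B(x_0,r)}v(\cdot,t_0)\geq c\,r^{1+\beta},\quad\text{for all small }r>0.
\]
\end{prop}

\begin{proof}
Let $p$ and $e$ be as in \eqref{eq:direction}, and assume that $x_0=0$.

\emph{Step 1: a barrier.} With $C$ from \eqref{eq:super}, take $\rho\in C_0^\infty(\R^{n+1})$ such that
\[
\rho(x,t)=t-t_0-p\cdot x-C|x|^2,\quad\text{near }(0,t_0).
\]
Near this point, $\rho>0$ implies $t>\tau(x)$, that is, $v>0$. Let $\Phi:=\rho_+^\beta$. At a point where $d:=\rho(x,t)>0$, the homogeneity of $K$ gives
\[
d^{2s-\beta}L\Phi(x,t)=\int_{\R^n}\Bigl(1-\frac12\sum_\pm\Bigl(\frac{\rho(x\pm dz,t)}{d}\Bigr)_+^\beta\Bigr)K(z)\d z.
\]
The functions $z\mapsto\rho(x+dz,t)/d$ equal $1$ at the origin, and their first and second derivatives are uniformly bounded. Hence, the expression in the outer brackets is bounded in absolute value by $C'\min\{|z|^2,|z|^\beta\}$, which is integrable against $K$ because $\beta<2s$. As $(x,t)\to(0,t_0)$ within $\{\rho>0\}$, these functions converge to $1-p\cdot z$. By dominated convergence and polar coordinates, $d^{2s-\beta}L\Phi\to-a\,c_\beta$, where
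\[
a:=\frac12\int_{\mathbb{S}^{n-1}}|p\cdot\theta|^{2s}K(\theta)\d\theta>0,\qquad c_\beta:=\int_0^\infty\frac{(1+r)^\beta+(1-r)_+^\beta-2}{r^{1+2s}}\d r.
\]
The function $\beta\mapsto c_\beta$ is convex on $(0,2s)$ and tends to $-1/(2s)$ as $\beta\to0$. Moreover, $c_s=0$, by the classical fact that $r_+^s$ is $s$-harmonic in $(0,\infty)$. Thus, $c_\beta>0$ for $s<\beta<2s$. Also, $c_\beta\to\infty$ as $\beta\to2s$. Consequently,
\[
d^{2s-\beta}P\Phi=\omega\beta d^{2s-1}-a\,c_\beta+o(1)
\]
has a negative limit in each of the cases in the statement. Let $I:=(t_0/2,2t_0)$. We conclude that there is a neighborhood $O\subset\R^n\times I$ of $(0,t_0)$ with
\[
v>0\quad\text{and}\quad P\Phi\leq0,\qquad\text{in }O\cap\{\Phi>0\}.
\]

\emph{Step 2: a Hopf lemma.} Let $Q\subset O$ be a compact neighborhood of $(0,t_0)$. For $0<\eta<1$ and $\epsilon>0$, set
\[
Z:=\epsilon\eta\Phi-D_\eta,\qquad\delta:=\epsilon\eta\|\Phi\|_\infty.
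\]
By \eqref{eq:mono}, $Z\leq\delta$ everywhere, and $Z\leq\delta-c\eta\leq-N\delta$ in $B^*\times I$ if $\epsilon$ is small, independently of $\eta$. In $O\cap\{Z>0\}$, we have $\Phi>0$ and hence $v>0$. Thus, $PD_\eta\geq0$ there by \eqref{eq:v}, and $PZ\leq0$. Lemma \ref{lem:key} gives $D_\eta\geq\epsilon\eta\Phi$ in $Q$. Since $\rho(he,t_0)\geq|p|h/2$ for small $h>0$, we obtain
\begin{equation}\label{eq:hopf}
v(he,t_0+\eta)\geq\epsilon\eta\,(|p|h/2)^\beta.
\end{equation}

\emph{Step 3: conclusion.} By \eqref{eq:direction}, $v(-he,t_0+|p|h/2)=0$ for small $h>0$. We apply \eqref{eq:second} to the points $(3he,t_0)$ and $(-he,t_0+|p|h/2)$, whose midpoint is $(he,t_0+|p|h/4)$. The delay is $O(h^2)$. Hence, for small $h$, the monotonicity of $v$ and \eqref{eq:hopf} yield
\[
v(3he,t_0)\geq2v(he,t_0+|p|h/8)\geq c\,h^{1+\beta}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:par} and \ref{thm:ell}]
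By Theorem \ref{thm:structure}, it is enough to show that, for every $t_0>0$, each $x_0\in\Gamma_{t_0}\setminus\Sigma_{t_0}$ is regular and that $\Gamma_{t_0}$ is of class $C^{1,\gamma}$ near $x_0$.

Consider first \eqref{eq:ell}. The contact set is a Lipschitz subgraph near $x_0$, so it has positive lower density. Proposition \ref{prop:nondeg}, with $\beta$ close to $s$, excludes the second alternative in Theorem \ref{thm:known}(a). Hence, the first one holds.

Now, consider \eqref{eq:par}. If $s\geq1/2$, Proposition \ref{prop:nondeg} shows that $x_0$ is not degenerate. By Theorem \ref{thm:known}(b), the graph of $\tau$ is a $C^{1,\gamma}$ hypersurface near $(x_0,t_0)$. Since $\tau$ is Lipschitz, it follows that $\tau$ is of class $C^{1,\gamma}$ near $x_0$. If $s<1/2$, this is Theorem \ref{thm:known}(c). In both cases, $\nabla\tau(x_0)\neq0$ because $x_0\notin\Crit(\tau)$. Thus, $x_0$ is regular, and the implicit function theorem completes the proof.
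\end{proof}

In the plane, the result takes the following form.

\begin{cor}
Let $n=2$ and $L$ be stable. Let $u$ solve \eqref{eq:ell}, or solve \eqref{eq:par} with $\varphi\geq0$. Then, there is a relatively closed set $E\subset(0,\infty)$ of measure zero such that, for $t\notin E$, the set $\Gamma_t$ is a finite union of disjoint closed $C^{1,\gamma}$ curves.
\end{cor}

\begin{proof}
We have $U\subset\supp\varphi$. For \eqref{eq:ell}, this follows from $u\geq0$. For \eqref{eq:par}, it follows from \eqref{eq:short}, since $g<0$ outside $\supp\varphi$. Hence, $\Crit(\tau)\cap\{a\leq\tau\leq b\}$ is compact for $0<a<b<\infty$, and $E:=\tau(\Crit(\tau))$ is closed in $(0,\infty)$. It has measure zero by Lemma \ref{lem:sard}. For $t\notin E$, the set $\Gamma_t$ is a compact one-dimensional $C^{1,\gamma}$ manifold.
\end{proof}

\begin{rem}
For \eqref{eq:ell} with $K$ smooth on the unit sphere, the free boundary is $C^\infty$ near regular points by \cite{AR}. Hence, $C^{1,\gamma}$ can be replaced by $C^\infty$ in Theorem \ref{thm:ell} for such kernels.
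\end{rem}

\begin{rem}
We do not claim that the exponent $n-2$ is optimal. In particular, we do not decide whether $\Sigma_t$ is empty for almost every $t$ when $n=3$. Semiconcavity alone cannot give this, because Sard's theorem fails for $C^2$ functions on $\R^3$.
\end{rem}

\end{document}
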